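# Normal deformations of closed manifolds: the bracket-generating case

Claude

*Autonomous unpublished manuscript*

**Abstract** The Normal Deformation Theorem of Rourke and Sanderson moves $M^n\subset W^w$ to be normal to a subbundle $\xi^t$ of $TW$, provided that $t+n<w$. We remove this inequality when $\xi$ is bracket generating of rank at least 3 and $M$ is closed of codimension at least 2. The result is a full $h$-principle for embeddings transverse to $\xi$, in which the derivative modulo $\xi$ can be prescribed up to an arbitrarily small error.

## 1 Introduction

The Normal Deformation Theorem [11] is an equivalent form of Gromov's theorem on directed embeddings [6; 2.4.5 (C′)]. It starts with a submanifold $M^n\subset W^w$ and a homotopy of rank $t$ subbundles of $TW$, the first of which is normal to $M$. If $t+n<w$, it gives a small isotopy making $M$ normal to the last bundle $\xi$. For closed $M$ the inequality is needed in general. We show that it is not needed if $\xi$ is bracket generating, $t\ge3$ and $w-n\ge2$, where "normal" is read as "transverse" once $t+n>w$. We also approximate the derivative modulo $\xi$, and determine the weak homotopy type of the space of solutions. The geometry is contained in the "steering lemma" below, which is proved in section 2. The theorems are stated and deduced in section 3.

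There are two close earlier results in the range $t+n\ge w$. Martínez-Aguinaga and del Pino [8] prove the $h$-principle for embedded transverse *curves*, when $w\ge4$ and $\xi$ has constant growth. Cardona and Presas [3] prove it for *contact* structures, assuming either that the complement is overtwisted or that the formal tangent planes meet $\xi$ strictly inside a proper symplectic subbundle. Here the dimension of $M$ and the corank and growth of $\xi$ are unrestricted, and neither extra hypothesis is needed in the contact case. The wrinkled embeddings of Eliashberg and Mishachev [4] also avoid the inequality, but they have cusps.

All objects are smooth, $M$ is closed, $W$ has no boundary and $k=w-t>0$. A vector or subbundle is *normal* to $M$ if it is independent of $TM$. The bundle $\xi$ is *bracket generating* if its local sections and their iterated Lie brackets span $TW$ at every point. Embed $W$ in a Euclidean space, so that vectors at different points can be compared, and let $\pi$ be orthogonal projection of $TW$ on $\xi^\perp$. A bundle monomorphism $F\colon TM\to TW$ is in *general position* if $\pi F$ has rank $\min(n,k)$ everywhere. An embedding is in general position if its derivative is. This means normal to $\xi$ if $t+n\le w$, and transverse to $\xi$ if $t+n\ge w$.

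We write $a\approx b$ if the construction in hand can make $|a-b|$ uniformly less than any given positive number. An isotopy $f_s$ of $f$ is *small* if $f_s\approx f$. Coordinates on $M$ are $x_1,\dots,x_n$, with coordinate fields $\partial_i$, and the vectors $G\partial_i$ are the *columns* of a linear map $G$. Given an index $j$ and a vector $Z$, call the pair $(G,Z)$ *admissible* if $Z$ and the columns $G\partial_i$, $i\ne j$, are independent, and $G+cZ\,dx_j$ is injective for all $c\ge0$. This holds in particular if $G$ is injective and $Z$ is normal to its image.

**Steering lemma** *Suppose that $\xi$ is bracket generating and $t\ge3$. Let $f\colon M\to W$ be an embedding, $\Omega$ an open subset of a chart of $M$, and $Z$ a section of $f^*\xi$ over $\Omega$ which forms part of a normal framing of $f|\Omega$. Fix $j$ and a vector field $v$ along $f$ with compact support in $\Omega$. Then there are a small isotopy $f_s$ of $f$, fixed outside a compact subset of $\Omega$, and a homotopy of sections $Z_s$ of $f_s^*\xi$ with $Z_0=Z$, such that on $\Omega$:*

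(a) *$\partial_if_s\approx\partial_if$ for $i\ne j$ and all $s$;*

(b) *$\pi\partial_jf_1\approx\pi(\partial_jf+v)$;*

(c) *$(df_s,Z_s)$ is admissible for all $s$.*

So one partial derivative can be changed at will modulo $\xi$ while the others hardly move. Condition (c) will keep track of the homotopy class of the result.

**Addendum** The lemma holds for families. All the data, including $\xi$, may depend on a point of a compact manifold $K$, possibly with boundary. Then $\Omega$ is an open subset of $(\text{chart})\times K$.

## 2 The proof of the steering lemma

A car can be moved sideways by repeated shunting, but its track crosses itself many times. If the ground rises slowly during the manoeuvre then the crossings disappear. We treat the $x_j$-curves of $M$ in this way. The ground is a hypersurface containing $M$, and it rises in the direction $Z$. This costs almost nothing modulo $\xi$, because $Z$ lies in $\xi$.

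Two lemmas are needed. The "bracket lemma" does the shunting, and the "egg-box lemma" supplies a hypersurface in which shunting is possible.

**Bracket lemma** *Let $Y_1,\dots,Y_m$ be vector fields on an open set $Q\subset\mathbb R^q$ which, with their iterated brackets, span at every point. Let $\Omega\subset\mathbb R^n$ be open, let $h\colon\Omega\to Q$ be any map and let $v\colon\Omega\to\mathbb R^q$ have compact support. Then there is a map $h'\approx h$, equal to $h$ outside a compact set, such that*
$$\partial_ih'\approx\partial_ih\quad(i\ne j),\qquad \partial_jh'\approx\partial_jh+v+\sum b_lY_l(h')$$
*for some compactly supported functions $b_l$.*

**Proof** Call a vector field $V$ *attainable* if the conclusion holds for every $h$ and every $v=aV(h)$, where $a$ is a compactly supported function. Each $Y_l$ is attainable, with $h'=h$.

If $V_1,\dots,V_r$ are attainable then the conclusion holds for $v=\sum a_\nu V_\nu(h)$. To see this, deal with the terms in turn. The functions $b_l$ produced by one move may be large, but they are fixed before the next move is chosen. So later moves can be made too small to affect the terms $b_lY_l$ appreciably.

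By a partition of unity every $v$ is such a sum, with the $V_\nu$ among the $Y_l$ and their iterated brackets. It therefore suffices to show that $[X,Y]$ is attainable when $X$ and $Y$ are.

Given $a$, choose a compactly supported function $b$ equal to 1 on the support of $a$. Evaluating the fields and their derivatives at $h(x)$, put
$$S(x,\theta)=a\sin\theta\,X+2b\cos\theta\,Y,\qquad T(x,\theta)=(a\cos\theta\,DX-2b\sin\theta\,DY)\,S .$$
The mean of $T$ over $\theta$ is $ab(DX\cdot Y-DY\cdot X)=-a[X,Y]$. Hence $R(x,\theta)=\int_0^\theta(T+a[X,Y])$ is periodic in $\theta$. For large $N$ define
$$h'(x)=h(x)+N^{-1/2}S(x,Nx_j)+N^{-1}R(x,Nx_j).$$
Then $h'-h$ and $\partial_ih'-\partial_ih$, $i\neq j$, are $O(N^{-1/2})$. Put $a_1=N^{1/2}a\cos Nx_j$ and $a_2=-2N^{1/2}b\sin Nx_j$. Taylor's formula gives
$$a_1X(h')+a_2Y(h')=N^{1/2}\partial_\theta S+T+O(N^{-1/2}),$$
and so
$$\partial_jh'=\partial_jh+a[X,Y](h)+a_1X(h')+a_2Y(h')+O(N^{-1/2}).$$
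Fix a large $N$. Since $X$ and $Y$ are attainable, a further move cancels the terms in $a_1$ and $a_2$. ∎

**Egg-box lemma** *Suppose that $\xi$ is bracket generating and $t\ge3$. Let $y_1,\dots,y_{t-1},z$ be $t$ of the coordinates in a chart of $W$, such that their differentials are independent on $\xi$ and $Z=\partial/\partial z$ lies in $\xi$. Let $X_1,\dots,X_{t-1},Z$ be the dual frame of $\xi$. Fix $c>0$ and a compact subset of the chart. Then for all sufficiently small $\delta>0$ the fields*
$$Y_i=X_i-c\sin(y_i/\delta)\,Z$$
*and their iterated brackets span, at each point of the compact set, the tangent space to the level set of $z-c\delta\sum\cos(y_i/\delta)$.*

**Proof** The $Y_i$ are tangent to these level sets. Call a vector *vertical* if it annihilates $z$ and all the $y_i$. The tangent space to a level set is spanned by the $Y_i$ and the vertical vectors, so we have to produce the latter.

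The fields $X_i$ and $Z$ take each of $y_l,z$ to a constant. Their brackets of length at least 2 are therefore vertical. Choose $r\ge2$ so that those of lengths $2,\dots,r$ span the vertical space throughout the compact set. We first solve the corresponding problem in a free Lie algebra.

**The model**

Take the free real Lie algebra on $e_1,\dots,e_{t-1},e$, graded by length, and let $\mathfrak n$ be the part of degree at least 2. Let $\mathfrak n_r$ be $\mathfrak n$ modulo terms of degree greater than $r$. For $\theta\in\mathbb R^{t-1}$ put
$$E_i(\theta)=e_i-c\sin\theta_i\,e,\qquad \nabla_iP=\partial P/\partial\theta_i+[E_i,P].$$
Let $L$ be the smallest vector space of functions $P\colon\mathbb R^{t-1}\to\mathfrak n$ which contains the $[E_i,E_l]$ and is closed under the $\nabla_i$ and under pointwise brackets. Its members are trigonometric polynomials. We claim:

$(*)$ *for every $\theta^0$, the values $P(\theta^0)$, $P\in L$, fill $\mathfrak n_r$.*

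These values form a subalgebra of the nilpotent Lie algebra $\mathfrak n_r$. So it is enough to show that they fill $\mathfrak m=\mathfrak n_r/[\mathfrak n_r,\mathfrak n_r]$. The maps $\operatorname{ad}e_i$ and $\operatorname{ad}e$ induce nilpotent operators $a_i$ and $b$ on $\mathfrak m$. These commute, since $\mathfrak n$ acts trivially on $\mathfrak m$. Put
$$\gamma(\theta)=c\sum\cos\theta_i,\qquad U(\theta)=\exp\Big(\sum\theta_ia_i+\gamma(\theta)b\Big).$$
Then $\partial(UP)/\partial\theta_i=U\nabla_iP$ in $\mathfrak m$.

Let $\mu$ be a linear functional on $\mathfrak m$ which vanishes on $U(\theta^0)P(\theta^0)$ for all $P\in L$. As $U(\theta^0)$ is invertible, we need only show that $\mu=0$. For $i\ne l$ the analytic function $\mu(U[E_i,E_l])$ vanishes at $\theta^0$ with all its derivatives, so it vanishes identically. For $m\in\mathfrak m$ define the polynomial
$$p_m(\eta,\zeta)=\mu\Big(\exp\Big(\sum\eta_ia_i+\zeta b\Big)m\Big).$$
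Expanding $[E_i,E_l]$, we find that
$$p_{[e_i,e_l]}(\eta,\gamma(\theta))-c\sin\theta_l\;p_{[e_i,e]}(\eta,\gamma(\theta))+c\sin\theta_i\;p_{[e_l,e]}(\eta,\gamma(\theta))=0$$
when $\eta=\theta$. By periodicity this holds for $\eta\in\theta+2\pi\mathbb Z^{t-1}$. It is polynomial in $\eta$, so it holds for all $\eta$.

Changing the sign of $\theta_i$ or of $\theta_l$ does not change $\gamma$. Hence the three terms vanish separately. Also $\gamma$ takes infinitely many values on the set where $\sin\theta_i\sin\theta_l\ne0$, so the three polynomials are zero. Since $t\ge3$, every index $i$ belongs to some pair $i\ne l$. Thus $p_m=0$ for all $m$ of degree 2. Reading off coefficients, $\mu$ kills every monomial in the $a_i$ and $b$ applied to such an $m$. These elements span $\mathfrak m$, so $\mu=0$ and $(*)$ is proved.

Now return to $W$. For $m$ in the free Lie algebra, let $\hat m$ be the vector field obtained by substituting $X_i$ for $e_i$ and $Z$ for $e$. For a finite sum $P=\sum P_\alpha(\theta)m_\alpha$, with $m_\alpha$ homogeneous of degree $d_\alpha$, put
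$$P^\delta=\sum P_\alpha(y/\delta)\,\delta^{d_\alpha}\hat m_\alpha .$$
Vertical fields annihilate functions of $y$, and $Y_i$ annihilates $y_l$ for $l\ne i$. So, for $P$ and $P'$ with values in $\mathfrak n$,
$$[\delta Y_i,\delta Y_l]=[E_i,E_l]^\delta,\qquad[\delta Y_i,P^\delta]=(\nabla_iP)^\delta,\qquad[P^\delta,P'^\delta]=[P,P']^\delta .$$
Therefore $P^\delta$ lies in the Lie algebra generated by the $Y_i$ whenever $P\in L$.

Let $m$ be a bracket of the generators of length $d$, where $2\le d\le r$. By $(*)$ and a partition of unity on the torus, there are finitely many $P_\nu\in L$ and periodic functions $c_\nu$ such that $\sum c_\nu P_\nu-m$ has only terms of degree greater than $r$. These do not depend on $\delta$. Hence
$$\delta^{-d}\sum c_\nu(y/\delta)P_\nu^\delta=\hat m+O(\delta)$$
uniformly on the compact set. The fields on the left are vertical, and the $\hat m$ span the vertical space. So for small $\delta$ the fields on the left span it too. ∎

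**Proof of the steering lemma** Choose an open set $\Omega'$ containing the support of $v$, with compact closure in $\Omega$. Extend $Z$ to a section of $\xi$ near $f(\overline{\Omega'})$. The rest of the normal framing, followed by the flow of $Z$, gives a chart
$$Q\times(-a,a),\qquad Q=\Omega'\times(\text{open ball})\subset\mathbb R^{w-1},$$
which meets $f(M)$ only in $f(\Omega')$. Here $Z=\partial/\partial z$, where $z$ is the last coordinate, and $f=(\iota,0)$, where $\iota(x)=(x,0)$.

At each point some $t-1$ of the coordinates of $Q$ have independent differentials on $\xi$. Decreasing $a$ if necessary, choose finitely many open balls $Q_\nu$, with compact closures in $Q$, such that one selection $y_1,\dots,y_{t-1}$ works throughout each $Q_\nu\times(-a,a)$. Choose them so that smaller concentric balls $Q'_\nu$ cover $\iota(\operatorname{supp}v)$. Write $v=\sum v_\nu$, where $v_\nu$ has compact support in an open set $\Omega_\nu$ with $\iota(\overline{\Omega_\nu})\subset Q_\nu'$. Put $S=\bigcup\overline{\Omega_\nu}$, and fix a compactly supported function $\chi$ on $\Omega'$ which equals $x_j$ on a neighbourhood $S'$ of $S$.

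For the moment we allow self-intersections. We work with maps of the form $(h,g\circ h)$, where $h\colon\Omega'\to Q$ and $g\colon Q\to\mathbb R$. Start with $h=\iota$ and $g=0$, and make the following move for each $\nu$ in turn.

Let $\phi$ have compact support in $Q_\nu$ and equal 1 on $Q'_\nu$, and put
$$g'=g+c\delta\phi\sum\cos(y_i/\delta).$$
For small $c$ and $\delta$ this is $C^1$-close to $g$. Apply the egg-box lemma, with $z-g$ in place of $z$, to the compact set $\overline{Q'_\nu}\times[-a/2,a/2]$. For small $\delta$ it gives sections $Y_l$ of $\xi$ which are tangent to the graph of $g'|Q'_\nu$ and generate its tangent bundle under brackets. Project them from this graph to fields $\bar Y_l$ on $Q'_\nu$. Apply the bracket lemma to these fields, to $h|\Omega_\nu$ and to the $Q$-component $\bar v_\nu$ of $v_\nu$. This gives $h'$, and we replace $(h,g)$ by $(h',g')$.

On the graph of $g'$ both $Z$ and $(\bar Y_l,0)$ lie in $\xi$. Hence
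$$\pi\partial_j(h',g'\circ h')\approx\pi(\partial_jh+\bar v_\nu,0),$$
with $\pi$ taken at the new image point. The vector on the right was fixed before the move, and the new point is arbitrarily close to the old one. So the move adds approximately $\pi v_\nu$ to $\pi\partial_j(h,g\circ h)$.

After the last move, $g$ is $C^1$-small with compact support, $h=\iota$ outside $S$, and
$$h\approx\iota,\qquad\partial_ih\approx\partial_i\iota\quad(i\ne j),\qquad\pi\partial_j(h,g\circ h)\approx\pi(\partial_jf+v).$$

Now we raise the ground. Choose a small $\lambda>0$ and put $h_s=(1-s)\iota+sh$. The isotopy is $(\iota,s\lambda\chi)$, $0\le s\le1$, followed by
$$f_s=(h_s,\;s\,g\circ h_s+\lambda\chi),\qquad 0\le s\le1.$$
Take $Z_s=\partial/\partial z$ over $\Omega'$ and $Z_s=Z$ elsewhere. Conditions (a) and (b) hold when $\lambda$ is small enough. The first stage consists of graphs over $\iota$, which are embedded and normal to $Z$. It remains to check the second stage.

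Suppose that $f_s(x)=f_s(x')$. Then $h_s(x)=h_s(x')$, and hence $\chi(x)=\chi(x')$. If neither point is in $S$ then $x=x'$. Otherwise, since $h\approx\iota$, the segment joining them lies in $S'$, so $x_j=x'_j$. The derivative of $h_s$ along this segment is then close to that of $\iota$, which forces $x=x'$.

Next suppose that $df_s(u)+cu_jZ=0$, where $u\in\mathbb R^n$ and $c\ge0$. Then $dh_s(u)=0$, and the last component reads $\lambda\,d\chi(u)+cu_j=0$. Outside $S$ the first equation gives $u=0$. On $S$ the second gives $(\lambda+c)u_j=0$. So $u_j=0$, and then $u=0$ because the $\partial_ih_s$, $i\ne j$, are independent. For the same reason $Z$ and the $\partial_if_s$, $i\ne j$, are independent. This proves (c), and the case $c=0$ completes the proof that $f_s$ is an embedding.

For the addendum, take the covers and cut-off functions in the product with $K$, and form brackets for each parameter value separately. The formulae are unchanged, and by compactness $r$ and all the constants can be chosen uniformly. ∎

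**Remarks** (1) Producing brackets by fast oscillation is a classical device of control theory; see Haynes and Hermes [7] and Sussmann and Liu [12]. Oscillating in one variable while nearly fixing the other derivatives is the basic move of convex integration [6]. Passing to a free Lie algebra and rescaling follows Rothschild and Stein [10]. For horizontal connectivity of hypersurfaces in contact manifolds, see Tan and Yang [13].

(2) The bracket lemma alone deals with *maps*, for any bracket-generating $\xi$. Given a bundle map $F$ over $f\colon M\to W$, write $F-df$ as a finite sum of terms $v\,dx_j$ supported in small charts, and apply the lemma to each in turn. This gives $f'\approx f$ with $\pi df'\approx\pi F$. It works in families, and relative to any closed set near which $F=df$. The $h$-principle for transverse maps of closed manifolds follows. This was posed by Gromov [6; page 84], and proved for analytic $\xi$ by del Pino and Shin [9] and for constant growth by Bhowmick [2].

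## 3 Normal deformations and the $h$-principle

We prove the theorem in tangential form and then deduce the normal form. A *formal solution* is a pair $(f,F_s)$, where $f\colon M\to W$ is an embedding and $F_s\colon TM\to TW$, $0\le s\le1$, is a path of monomorphisms over $f$, with $F_0=df$ and $F_1$ in general position. It is *genuine* at the points where $F_s=df$ for all $s$.

**General Position Theorem** *Suppose that $M^n$ is closed, that $w-n\ge2$ and that $\xi$ is bracket generating of rank $t\ge3$. Let $(f,F_s)$ be a formal solution and let $\varepsilon>0$. Then $(f,F_s)$ can be deformed through formal solutions to a genuine one, with $f$ and $\pi F_1$ changing by less than $\varepsilon$ throughout. In particular the final embedding $f'$ is in general position and $|\pi df'-\pi F_1|<\varepsilon$.*

*The same holds for families over a compact manifold $K$, on which $\xi$ may also depend. If the family is genuine near a closed set $C\subset M\times K$, then the deformation can be fixed near $C$.*

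The proof alternates between compressing $M$, to obtain the field $Z$, and steering one partial derivative. We use the case $t=1$ of the Normal Deformation Theorem and its addenda [11; section 3], in the following form.

*Let $T$ be a closed submanifold of codimension at least 2 in a manifold $V$. Let $\zeta_{p,s}$ be a family of nowhere zero vector fields on $V$, where $p$ ranges over a manifold and $0\le s\le1$, with $\zeta_{p,0}$ normal to $T$. Then there is a family of isotopies $\tau_{p,s}$ of the inclusion, with $\zeta_{p,s}$ normal to $\tau_{p,s}(T)$ for all $p$ and $s$.*

We need a version which respects the derivatives already dealt with. By a *patch* we mean an open ball $B$, with closure inside a chart of $M$, together with an orthonormal trivialisation $TW=\mathbb R^t\oplus\mathbb R^k$ near $f(\bar B)$ in which $\xi=\mathbb R^t$. For families, $B$ is the product of such a ball with a ball or half-ball in $K$. Over a patch bundle maps are matrices, and the same matrices define bundle maps over any map near $f$.

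**Controlled compression lemma** *Suppose that $w-n\ge2$. Let $\Omega$ be an open subset of a patch and $D\subset\Omega$ a compact set. Let $Z_s\colon\Omega\to\mathbb R^w$ be a homotopy such that $Z_0$ is normal to $f$ and $Z_s$ never lies in the span of $\partial_1f,\dots,\partial_{j-1}f$. Then there is a small isotopy $f_s$, fixed outside a compact subset of $\Omega$, such that for all $s$ we have $\partial_if_s\approx\partial_if$ for $i<j$ and $Z_s$ is normal to $f_s$ on $D$. If $Z_s$ is independent of $s$ near a closed set $C$, the isotopy can be fixed near $C$. The same holds for families.*

**Proof** Write $x=(x',x'')\in\mathbb R^{j-1}\times\mathbb R^m$, where $m=n-j+1$. Take tubular coordinates in $\mathbb R^{j-1}\times\mathbb R^m\times\mathbb R^{w-n}$ with $f(x)=(x',x'',0)$. For $p\in\Omega$ let $\zeta_{p,s}\ne0$ be the component of $Z_s(p)$ in the last two factors. Regard it as a constant vector field on $T^m\times\mathbb R^{w-n}$, where $T^m$ is the torus. Then $\zeta_{p,0}$ is normal to $T^m\times0$.

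Apply the quoted theorem, with $p$ as the parameter, and lift to the universal cover. We obtain embeddings
$$\tau_{p,s}(\theta)=(\theta,0)+\sigma_{p,s}(\theta)$$
of $\mathbb R^m$, normal to $\zeta_{p,s}$, with $\sigma$ periodic in $\theta$ and $\sigma_{p,0}=0$.

Choose $\beta\colon\Omega\to[0,1]$ with compact support in $\Omega-C$, equal to 1 at all points of $D$ where $Z_s$ depends on $s$. Replace $\tau_{p,s}$ by $\tau_{p,\beta(p)s}$. Normality still holds for $p\in D$, and $\sigma$ now has compact support in $p$. By compactness and periodicity there is a $c>0$ such that $|\tau_{p,s}(\theta)-\tau_{p,s}(\tilde\theta)|\ge c|\theta-\tilde\theta|$ for all values of the variables. For large $N$ put
$$f_s(x)=\big(x',\,N^{-1}\tau_{x,s}(Nx'')\big).$$
Then $f_s=f+O(1/N)$ and
$$df_s=\mathrm{id}\oplus d\tau_{x,s}(Nx'')+O(1/N).$$
The leading terms range over a compact set of monomorphisms which does not depend on $N$. So for large $N$ the map $f_s$ is an immersion, is normal to $Z_s$ on $D$, and has $\partial_if_s\approx\partial_if$ for $i<j$.

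Points with different $x'$ have different images. For points with the same $x'$ we have $|f_s(x)-f_s(\tilde x)|\ge(c-O(1/N))|x-\tilde x|$. So $f_s$ is an embedding. For families, include the point of $K$ in $p$. ∎

**Proof of the theorem** We suppress $K$ from the notation. Paths will be reparametrised and joined smoothly without comment.

A path $E_s$ of injective matrices can be *covered* by automorphisms $A_s$, meaning that $A_0=1$ and $A_sE_0=E_s$. To do this, solve $\dot A=\dot E(E^{T}E)^{-1}E^{T}A$. The solution depends smoothly on the path, and is the identity if the path is constant.

Cover $M\times K$ by finitely many compact sets $D$, each inside a patch $B$. Order the coordinates, and take the patches small enough, so that the first $\min(n,k)$ columns of $\pi F_1$ are independent on $\bar B$. We shall make finitely many deformations, each changing $f$ and $\pi F_1$ by an arbitrarily small amount. So the patches keep their properties and $F_1$ stays in general position.

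It suffices to make the solution genuine near one $D$, keeping it fixed near $C$. We can then add $D$ to $C$ and pass to the next patch. We work one column at a time. Suppose that
$$F_s\partial_i=\partial_if\quad\text{for all $s$ and all }i<j\tag{$H_j$}$$
holds on an open neighbourhood $\Omega\subset B$ of $D$. This is vacuous for $j=1$ and is the required conclusion for $j=n+1$. We obtain $(H_{j+1})$ near $D$ in three steps. Fix a compact neighbourhood $D_1\subset\Omega$ of $D$, and a function $\beta$ with values in $[0,1]$ and compact support in $\operatorname{int}D_1$, equal to 1 on an open neighbourhood $\Omega_2$ of $D$.

*Step 1: compression.* The space $\mathbb R^t\cap\operatorname{im}F_1$ has constant dimension $\max(0,n-k)<t$. Since $B$ is contractible, there is a map $Z\colon B\to\mathbb R^t$ which is everywhere normal to $\operatorname{im}F_1$. Cover $F_s$ by $A_s$ and put $Z_s=A_{1-s}^{-1}Z$. Then $Z_0$ is normal to $f$. On $\Omega$ each $A_s$ fixes $\partial_1f,\dots,\partial_{j-1}f$, so $Z_s$ avoids their span.

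Let $f_s$ be the isotopy given by the controlled compression lemma for $D_1$. Deform the formal solution through
$$\big(f_u,\;A_s\,df_{u(1-s)}\big),\qquad 0\le u\le1.$$
The matrix at $s=1$ remains $F_1$. At $u=1$ the path is $A_s\,df_{1-s}$, and on $D_1$ this is normal to $A_sZ_{1-s}=Z$. For $i<j$ its $i$th column there is approximately $A_s\partial_if=F_1\partial_i$.

Rename the result $(f,F_s)$. On $D_1$ we now have, for all $s$, that $Z$ is normal to $\operatorname{im}F_s$ and $F_s\partial_i\approx F_1\partial_i$ for $i<j$.

*Step 2: steering.* Put $\Omega_1=\operatorname{int}D_1-C$. The bundles $\mathbb R^w/(\operatorname{im}F_s+\mathbb RZ)$ over $\Omega_1$ are isomorphic for all $s$. The one for $s=1$ extends over $B$, so they are trivial. Thus $Z$ is part of a normal framing of $f|\Omega_1$. The field $v=\beta(F_1\partial_j-\partial_jf)$ vanishes near $C$, so it has compact support in $\Omega_1$. Apply the steering lemma.

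Carry the formal solution along the resulting isotopy $f_u$, by going back through the derivatives from $df_u$ to $df$ and then along $F_s$. We finish with a path $G_s$ from $df_1$ to $F_1$, which we take to be stationary near its ends. Over $\Omega_1$ it comes with vectors $Z'_s\in\mathbb R^t$ such that $(G_s,Z'_s)$ is admissible. On $\Omega_2$ we have $G_s\partial_i\approx G_1\partial_i$ for $i<j$, and $\pi G_0\partial_j\approx\pi G_1\partial_j$.

We extend the last estimate to all $s$, keeping the ends of the path fixed. Let $\ell\colon[0,1]\to[0,1]$ be 0 near 0 and 1 near 1, and put
$$V_s=\beta\big((1-\ell(s))\,\pi G_0\partial_j+\ell(s)\,\pi G_1\partial_j-\pi G_s\partial_j\big).$$
This has compact support in $\Omega_1\times(0,1)$. Let $\rho\ge0$ have compact support in the same set and equal 1 on the support of $V$. First add $c\rho Z'_s$ to the $j$th column of $G_s$, letting $c$ increase from 0 to a large value. The matrices stay injective by admissibility. Then add $uV_s$ to that column, letting $u$ increase from 0 to 1. Since $Z'_s$ is independent of the other columns, compactness shows that the matrices stay injective if $c$ is large enough.

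Call the new path $G_s$ again. As $\pi Z'_s=0$, we now have
$$\pi G_s\partial_i\approx\pi G_1\partial_i\quad\text{on }\Omega_2,\text{ for all $s$ and all }i\le j.$$

*Step 3: straightening.* This step takes place over $\Omega_2$ and does not move the embedding. Let $\psi_s$ be the matrix whose first $j$ columns are those of $\pi G_s$ and whose other columns are those of $\pi G_1$. Then $\psi_s\approx\pi G_1$, so its first $\min(n,k)$ columns are independent. We construct monomorphisms $\tilde G_s$ which have the same first $j$ columns as $G_s$ and satisfy $\tilde G_1=G_1$ and $\pi\tilde G_s=\psi_s$.

If $n\le k$, take the remaining columns from $G_1$. If $n>k$, let $T_s$ be the upper triangular matrix which fixes $\partial_1,\dots,\partial_k$, and adds to each later $\partial_i$ the combination of these that moves it into $\ker\psi_s$. A matrix $G$ with $\pi G=\psi_s$ is injective exactly when the last $n-k$ columns of $GT_s$, which lie in $\mathbb R^t$, are independent. We specify the columns of $\tilde G_sT_s$ as follows.

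- The first $j$ are those of $G_sT_s$.
- Those numbered $j+1,\dots,k$, if any, are those of $G_1$.
- Columns $k+1,\dots,j$ of $G_sT_s$ form a path of frames in $\mathbb R^t$, empty if $j\le k$. Cover it by automorphisms of $\mathbb R^t$, starting from $s=1$. The remaining columns are the images under these automorphisms of the corresponding columns of $G_1T_1$.

Since $T_s$ is upper triangular, $\tilde G_s$ has the stated properties.

Now prolong the path $G_s$ gradually, by following it with $\tilde G_{1-s}$. The image under $\pi$ of its end changes arbitrarily little. In the prolonged path the first $j$ columns go out and return by the same route. Contract this loop by retracing, and for each $s$ cover the contraction by automorphisms of $\mathbb R^w$. Applying these deforms the prolonged path, with its ends fixed, to one whose first $j$ columns are constant.

Finally multiply the time of this whole deformation by a cut-off function which is supported in $\Omega_2$ and equals 1 near $D$. This gives $(H_{j+1})$ near $D$. All three steps are stationary near $C$, and the theorem follows by induction. ∎

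**Addenda** (1) *Under the hypotheses of the theorem, the inclusion of the space of embeddings in general position into the space of formal solutions is a weak homotopy equivalence.* Indeed, take a disc of formal solutions which is genuine over the boundary. The conditions are open, so we may assume that it is smooth and genuine near the boundary. Now apply the theorem with $K$ the disc and $C=M\times\partial K$.

(2) The estimate on $\pi df'$ controls the structure induced on $M$. If $n>k$, the plane field $(df')^{-1}\xi$ approximates $F_1^{-1}\xi$. If $\xi=\ker\alpha$, the 1-form $f'^*\alpha$ approximates $\alpha\circ F_1$.

**Extended Normal Deformation Theorem** *Let $M^n$ be a closed submanifold of $W^w$ with $w-n\ge2$. Let $\xi_s$ be a homotopy of subbundles of $TW$ of rank $t\ge3$, defined near $M$. Suppose that $M$ is in general position with respect to $\xi_0$ and that $\xi_1$ is bracket generating. Then, whatever the value of $t+n$, there is an arbitrarily small isotopy carrying $M$ into general position with respect to $\xi_1$. If every $\xi_s$ is bracket generating, the isotopy can be chosen so that at each time $s$ it is in general position with respect to $\xi_s$.*

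**Proof** Replace $W$ by a neighbourhood on which the bundles are defined, and let $f$ be the inclusion. Choose automorphisms $A_s$ of $TW|M$ with $A_0=1$ and $A_s\xi_0=\xi_s$. Then $(f,A_s\,df)$ is a formal solution for $\xi_1$, and the General Position Theorem gives the first statement.

For the second take $K=[0,1]$. Let $\ell\colon K\to K$ vanish near 0 and be uniformly close to the identity. General position is an open condition, so $(f,A_{s\ell(\kappa)}df)$ is a formal solution for $\xi_\kappa$, for every $\kappa\in K$. It is genuine for $\kappa$ near 0. The theorem for families, with $C=M\times0$, produces embeddings indexed by $\kappa$. These form the required isotopy. ∎

**Final remarks** (1) A hypothesis on brackets is needed. Suppose that $\xi$ fails to be bracket generating throughout some open set. Near a point of this set where the brackets have greatest rank, Frobenius' theorem gives a submersion $\varphi$ to $\mathbb R$ with $d\varphi|\xi=0$. Let $\max(2,k)\le n\le w-2$, and let $M=\partial(S^1\times D^n)\subset\mathbb R^{n+1}\subset\mathbb R^w$ lie in a small chart there. Its Gauss map has degree $\chi(S^1\times D^n)=0$, so its tangent planes can be rotated to a constant plane transverse to $\xi$. But no nearby closed submanifold is transverse to $\xi$ at a maximum of $\varphi$. So in these dimensions, among bundles of rank at least 3 whose brackets span a subbundle, the General Position Theorem holds precisely for the bracket-generating ones.

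(2) The General Position Theorem is false for $t=2$. In the standard contact $\mathbb R^3$ the self-linking number is an invariant of formal solutions, and takes every odd value on unknots. By Bennequin's inequality [1] it is negative on genuine transverse unknots. This does not rule out the bare existence of an isotopy to a transverse position, which Gompf [5] has proved for tori with trivial normal bundle in Engel manifolds. We do not settle that question for general bundles of rank 2. Nor does the method apply to hypersurfaces, which are covered in [3] when $\xi$ is a contact structure and the complement is overtwisted.
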